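\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}

\title{Critical sets and panchromatic colorings of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $p(n,r)$ be the least number of edges of an $n$-uniform hypergraph whose vertices cannot be given $r$ colors so that all colors appear on each edge. We prove that $p(n,r)\ge c_\eps\left(\frac nr\right)^{1-\eps}\left(\frac r{r-1}\right)^n$ for every $\eps>0$ and all $2\le r\le n$. For fixed $r$, the best exponent known before was $1-1/r$. In particular, an $n$-uniform hypergraph without property $B$ has at least $n^{1-o(1)}2^n$ edges. Up to the $o(1)$, this is the lower bound conjectured by Erd\H os and Lov\'asz.

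\section{Introduction and related work}

A coloring of the vertices of a hypergraph $H=(V,E)$ with $r$ colors is called \emph{panchromatic} if all $r$ colors occur on every edge. Such colorings go back to Erd\H os and Lov\'asz \cite{EL}. In 2002, Kostochka \cite{Kost} introduced $p(n,r)$, the smallest size of an $n$-uniform hypergraph that has no panchromatic $r$-coloring.

The case $r=2$ is the classical problem on property $B$, where one writes $m(n)=p(n,2)$. Erd\H os \cite{Erd} showed in 1964 that $m(n)=O(n^22^n)$, and in 1975 Erd\H os and Lov\'asz \cite{EL} suggested that the true order is $n2^n$. Beck \cite{Beck} obtained $m(n)\ge n^{1/3-o(1)}2^n$ in 1978. In 2000, Radhakrishnan and Srinivasan \cite{RS} proved
\begin{equation}\label{eq:RS}
m(n)\ge c\left(\frac n{\ln n}\right)^{1/2}2^n .
\end{equation}
Cherkashin and Kozik \cite{CK} later derived \eqref{eq:RS} from the ordered chains of Pluh\'ar \cite{Pl}, and Grill and Linzmayer \cite{GL} sharpened that argument for small $n$. To our knowledge, the order of magnitude in \eqref{eq:RS} has not been improved.

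For general $r$, Rozovskaya and Shabanov \cite{RSh} and Cherkashin \cite{Ch} proved, respectively, the lower and the upper bound in
\[
\frac1{2r^2}\left(\frac n{\ln n}\right)^{1/2}\left(\frac r{r-1}\right)^n\le p(n,r)\le c\,\frac{n^2\ln r}{r}\left(\frac r{r-1}\right)^n,
\]
the former for $r<n/(2\ln n)$. The paper \cite{Ch} also has lower bounds that are better for large $r$. The work closest to ours is that of Akhmejanova and Balogh \cite{AB}, published jointly with Shabanov. They extended the chain method to panchromatic colorings and showed that
\begin{equation}\label{eq:AB}
p(n,r)\ge\frac1{20r^2}\left(\frac n{\ln n}\right)^{\frac{r-1}r}\left(\frac r{r-1}\right)^n\qquad\text{for } r\le\sqrt[3]{\frac n{100\ln n}} .
\end{equation}
In \cite{AL} this bound is quoted for the longer range $3<r\le\sqrt{n/(100\ln n)}$.

\section{Our results}

Our main theorem raises the exponent $\frac{r-1}r$ in \eqref{eq:AB} to $1-\eps$, and it holds for any number of colors.

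\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $c_\eps>0$ such that for all $2\le r\le n$
\[
p(n,r)\ge c_\eps\left(\frac nr\right)^{1-\eps}\left(\frac r{r-1}\right)^n .
\]
\end{theorem}

The case of two colors improves \eqref{eq:RS}.

\begin{corollary}
We have $m(n)\ge n^{1-o(1)}2^n$.
\end{corollary}

When $r$ grows slowly with $n$, Theorem \ref{thm:main} does not imply \eqref{eq:AB}. For this range we gain a factor of order $r$ by a separate short argument.

\begin{theorem}\label{thm:explicit}
If $2\le r\le\sqrt{n/(6\ln n)}$, then
\[
p(n,r)\ge\frac1{2000\,r}\left(\frac n{\ln n}\right)^{\frac{r-1}r}\left(\frac r{r-1}\right)^n .
\]
\end{theorem}

So for large $n$ the bound \eqref{eq:AB} is improved for every $r$: by Theorem \ref{thm:main} if $r\le100$, and by Theorem \ref{thm:explicit} otherwise. We have not been able to remove the $\eps$ from Theorem \ref{thm:main}, and we do not improve the upper bounds.

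\subsection{Methods}

One would like to repair a red edge by making a few of its vertices blue, but this may complete a blue edge. Our main tool says that, as long as blue edges are few, almost every choice is safe. Given a red--blue coloring and a family $\cB$, call a set $I$ \emph{critical} if $I$ is exactly the set of red vertices of some member of $\cB$.

\begin{theorem}\label{thm:critical}
For all $0<\eps<1$, $C\ge1$ and $\ell\in\mathbb N$ there is $\delta>0$ such that the following holds for large $n$. Let $|V|\le n^C$, and let $\cA,\cB$ be families of subsets of $V$ such that $|A|\le n$ for all $A\in\cA$ and
\[
\sum_{A\in\cA}2^{-|A|}\le n^C,\qquad\sum_{B\in\cB}2^{-|B|}\le n^C .
\]
Color $V$ red and blue uniformly at random. Then the following event has probability less than $n^{-C}$: at most $n^{1-\eps}$ members of $\cB$ are entirely blue, and some entirely red $A\in\cA$ contains more than $n^{\ell-\delta}$ critical sets of size $\ell$.
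\end{theorem}

The proof considers an observer who sees part of the coloring and a random sample of $A$. If the event occurs, then many members $B$ are blue outside $A$, and nearly all of them meet $A$. So the observer expects such a $B$ to meet $A$. We arrange that, once told the true intersection, the observer expects no further common vertex. This change of prediction is carried by a certain set of vertices, and samples of very different sizes lead to disjoint sets. Adding up their contributions contradicts an entropy bound.

Several ingredients are borrowed. Conditioning on a random sample and measuring the effect by entropy is the pinning technique of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}; see also \cite{CE,KS}. Condition \eqref{eq:spread} below is a form of Talagrand's spreadness \cite{Tal}. Making repairs on a sparse random set goes back to Beck \cite{Beck}. The reduction from $r$ colors to two or three uses the pipage rounding of Ageev and Sviridenko \cite{AS}. The proof of Theorem \ref{thm:explicit} refines the chain arguments of \cite{Pl,CK,AB}.

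Sections \ref{sec:alg} and \ref{sec:analysis} deduce the cases of two and three colors from Theorem \ref{thm:critical}. Section \ref{sec:aux} contains three auxiliary lemmas. Theorems \ref{thm:critical}, \ref{thm:main} and \ref{thm:explicit} are proved in Sections \ref{sec:critical}, \ref{sec:main} and \ref{sec:explicit}.

Throughout, families and hypergraphs may have repeated members. A \emph{$q$-random subset} contains each element independently with probability $q$, and \emph{whp} means with probability $1-o(1)$.

\section{The coloring algorithm}\label{sec:alg}

The reduction to few colors does not preserve uniformity, so we let the edge sizes vary by a constant factor.

\begin{proposition}\label{prop:few}
Let $0<\eps<1/2$, $s\in\{2,3\}$, $w=1-1/s$, and let $n$ be large. If all edges of $H$ have size between $n/17$ and $n$, and $\sum_{A\in E}w^{|A|}\le n^{1-2\eps}$, then $H$ has a panchromatic $s$-coloring.
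\end{proposition}

We first shrink the vertex set. Map $V$ uniformly at random to a set of size $n^3$; a panchromatic coloring of the image pulls back to $H$. The number $b_A$ of vertices lost by an edge $A$ is dominated by $\mathrm{Bin}(n,n^{-2})$, so $\EE\, n^{b_A}\le e$. There are at most $n2^n$ edges, so whp $b_A\le n/200$ for all $A$. The expectation of $\sum w^{|A|}$ grows by a factor at most $e$. Hence we may assume that
\[
|V|\le n^3,\qquad n/20\le|A|\le n\ \text{ for all }A\in E,\qquad\sum_{A\in E}w^{|A|}\le n^{1-\eps}.
\]
The coloring is produced in three steps.

\begin{enumerate}
\item Leave a $\pi$-random set $U\subseteq V$ uncolored, where $\pi=40\ln n/n$. Give the other vertices independent uniform colors from $[s]$. Call a pair $(A,i)$ \emph{open} if no vertex of the edge $A$ has color $i$.

\item For colors $i\ne j$, let $V_{ij}$ consist of $U$ and the vertices of colors $i$ and $j$. For an edge $A$ and a set $I\subseteq A\cap V_{ij}$ with $1\le|I|\le82$, define the \emph{load} of $I$ as
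\[
\sum_B w^{|(B\cap U)\setminus A|},
\]
where $B$ runs over the edges that satisfy $B\cap A\cap V_{ij}=I$ and have no vertex of color $j$ outside $A$. Call $I$ \emph{heavy} for $(A,i,j)$ if its load is at least $n^{-\eps/4}$. For each open pair $(A,i)$, obtain $A^{(i)}$ from $A\cap U$ by deleting every subset of $A\cap U$ that is heavy for some $j\ne i$.

\item Color $U$ so that $A^{(i)}$ receives color $i$ for every open pair $(A,i)$.
\end{enumerate}

If Step 3 can be carried out, the result is panchromatic. We show that whp it can.

\section{Analysis of the algorithm}\label{sec:analysis}

\subsection{Open pairs}

A pair $(A,i)$ is open with probability $(w+\pi/s)^{|A|}\le n^{40}w^{|A|}$, so the expected number of open pairs is $o(n^{41})$. We also have
\begin{equation}\label{eq:weight}
\EE\left[\one\{(A,i)\text{ is open}\}\,w^{|A\cap U|}\right]=w^{|A|}.
\end{equation}

\begin{claim}\label{cl:open}
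Whp every open pair $(A,i)$ satisfies $\ln\ln n\le|A\cap U|\le\ln^2n$, and any two open pairs $(A,i)$, $(B,j)$ with $i\ne j$ satisfy $|A\cap B\cap U|\le82$.
\end{claim}

\begin{proof}
The probability that $(A,i)$ is open and $|A\cap U|=b$ equals
\[
\binom{|A|}b\pi^b\big((1-\pi)w\big)^{|A|-b}\le w^{|A|}n^{-2}\frac{(120\ln n)^b}{b!}.
\]
Summing over $A$, $i$ and the excluded values of $b$ gives $o(1)$.

Now let $t=|A\cap B|$. A vertex avoids both $i$ and $j$ with probability at most $1-2/s+\pi\le0.8w^2$. So both pairs are open and $|A\cap B\cap U|\ge83$ with probability at most
\[
n^{80}w^{|A|+|B|}\binom t{83}(4\pi)^{83}0.8^{t-83}=O\big(n^{80}\pi^{83}w^{|A|+|B|}\big).
\]
The sum over all $A,B,i,j$ is $O(n^{82}\pi^{83})=o(1)$.
\end{proof}

\subsection{Heavy sets}

\begin{claim}\label{cl:heavy}
Whp every open pair satisfies $|A^{(i)}|\ge|A\cap U|-O(1)$, with a constant depending only on $\eps$.
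\end{claim}

\begin{proof}
Fix $i\ne j$. Take $\delta\in(0,1)$ for which Theorem \ref{thm:critical} holds with $\eps/3$, $C=41$ and every $\ell\le82$. Given $A$, call $F\subseteq A\cap V_{ij}$ with $|F|\le81$ \emph{sparse} if, for every $\ell\ge1$, at most $2n^{\ell-\delta}$ heavy sets of size $|F|+\ell$ contain $F$. We first show that whp, for every open $(A,i)$, all $F\subseteq A\cap U$ with $|F|\le81$ are sparse.

Condition on $U$ and $V_{ij}$, and put $V'=V_{ij}\setminus U$. Regard $j$ as red and $i$ as blue, so that $V'$ is colored uniformly. Let $\cA=\{A\cap V':A\in E\}$. The set $A\cap V'$ is red exactly when $(A,i)$ is open. Form $\cB$ by keeping each set $B\cap V'$, $B\in E$, independently with probability $\min\{1,n^{\eps/2}w^{|B\cap U|}\}$.

Both sums in Theorem \ref{thm:critical} are at most the conditional expectation of the number of open pairs, so whp they are at most $n^{41}$. By \eqref{eq:weight}, the expected number of blue members of $\cB$ is at most $n^{1-\eps/2}$, so whp there are at most $n^{1-\eps/3}$ of them. Hence whp, for every open $(A,i)$ and $\ell\le82$, the set $A\cap V'$ contains at most $n^{\ell-\delta}$ critical $\ell$-sets.

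Let $(A,i)$ be open, $F\subseteq A\cap U$ and $I\subseteq A\cap V'$, and suppose that $F\cup I$ is heavy. Every edge counted in the load of $F\cup I$ has $I$ as its set of red vertices. Given Step 1, the probability that none of these edges is kept is at most $\exp(-2^{-82}n^{\eps/4})$. Whp there are only polynomially many triples $(A,F,I)$, so whp all these sets $I$ are critical. By Claim \ref{cl:open}, at most $n^{\ell-1}\ln^2n$ subsets of $A$ of size $\ell$ meet $U$. This proves the assertion about sparse sets.

Next fix an edge $A$. Condition on $V_{ij}$, on Step 1 outside $A$, and on $(A,i)$ being open. This determines the heavy and the sparse sets, while $A\cap U$ is a $\pi'$-random subset of $A\cap V_{ij}$ with $\pi'\le3\pi$. Let $h=\lceil42/\delta\rceil$. Consider the event that $U$ contains a sparse set $F$ and $h$ heavy sets that properly contain $F$ and are pairwise disjoint outside $F$. Its probability is at most
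\[
\sum_{b=0}^{81}(3\pi n)^b\left(\sum_{\ell=1}^{82}2n^{-\delta}(3\pi n)^\ell\right)^h\le n^{-41}.
\]
So whp it occurs for no open pair. Then the heavy subsets of $A\cap U$ contain no sunflower with $h+1$ members, that is, no $h+1$ sets with equal pairwise intersections. By the Erd\H os--Rado lemma \cite{ER}, a family of distinct $b$-sets with no such sunflower has at most $b!\,h^b$ members. So Step 2 deletes a bounded number of vertices.
\end{proof}

\subsection{Completing the coloring}

We use the lopsided local lemma \cite{ES}, \cite[Chapter 5]{AlS} in the following form. Let a graph be given on a finite set of events, each of probability less than $1/2$. Suppose that the probability of an event never increases when we condition on the failure of any set of its non-neighbors, and that the probabilities of its neighbors sum to at most $1/4$. Then with positive probability no event occurs.

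\begin{proof}[Proof of Proposition \ref{prop:few}]
Fix an outcome of Step 1 that satisfies Claims \ref{cl:open} and \ref{cl:heavy}, and color $U$ uniformly at random. For an open pair $(A,i)$, the bad event is that $A^{(i)}$ misses color $i$. Its probability is $O(w^{|A\cap U|})=o(1)$. Join $(A,i)$ and $(B,j)$ if $i\ne j$ and $A^{(i)}\cap B^{(j)}\ne\emptyset$.

Take a coloring conditioned on the bad event of $(A,i)$, and change each vertex of $A^{(i)}$ to color $i$ with probability $1/s$. The result is a uniform coloring, and the change creates no bad event of a non-neighbor. So avoiding a set of non-neighbors is no more likely under the conditioning than without it. By Bayes' formula this is the first hypothesis of the local lemma.

If $(B,j)$ is a neighbor of $(A,i)$, then $I=B\cap A\cap V_{ij}$ lies in $U$ and has at most $82$ elements. It meets $A^{(i)}$, so it is not heavy, and $B$ is counted in its load. The probabilities of the neighbors therefore sum to $O\big((\ln^2n)^{82}n^{-\eps/4}\big)=o(1)$. So Step 3 can be carried out.
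\end{proof}

\section{Auxiliary calculations}\label{sec:aux}

We write $D(\PP\|\QQ)$ for relative entropy. If $\PP\le M\QQ$ pointwise, then $D(\PP\|\QQ)\le\ln M$.

\begin{lemma}\label{lem:chain}
Let $\PP$ and $\QQ$ be two laws of $(G,\xi_1,\dots,\xi_N)$, where $\xi_u\in\{0,1\}$. Let $p_u$ and $q_u$ be the probabilities that $\xi_u=1$ given $G,\xi_1,\dots,\xi_{u-1}$ under $\PP$ and $\QQ$. Then
\[
\EE_{\PP}\sum_u2(p_u-q_u)^2\le D(\PP\|\QQ),\qquad
\EE_{\PP}\sum_u\big(\sqrt{p_u}-\sqrt{q_u}\big)^2\le D(\PP\|\QQ).
\]
\end{lemma}

\begin{proof}
The relative entropy of two Bernoulli laws with parameters $p,q$ is at least $2(p-q)^2$ and at least $(\sqrt p-\sqrt q)^2$. Now apply the chain rule.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $\omega$ be a measure on a finite family, each member $B$ of which carries a $j$-set $T_B\subseteq W$. Suppose that $\omega\{B:I\subseteq T_B\}\le b^{|I|}/L$ for all $I\ne\emptyset$. Let $P$ be a $q$-random subset of $W$, and let $h\in\mathbb N$ satisfy $2jhb\le q$. For a function $g$ with values in $[0,1]$ put
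\[
\bar g=\sum_B\omega(B)g(B),\qquad\hat g=\sum_B\omega(B)g(B)\,q^{-j}\,\one\{T_B\subseteq P\}.
\]
\begin{enumerate}
\item[(i)] With probability at least $1-2^{-h}$ we have $\hat g\le2\bar g+2/L$.
\item[(ii)] If $\bar g\ge16jhb/(qL)$, then with probability at least $1-2^{-h}$ we have $\hat g\ge\bar g/(2h^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any set $F$,
\begin{equation}\label{eq:overlap}
\sum_{B:\,T_B\cap F\ne\emptyset}\omega(B)\,q^{-|T_B\cap F|}\le\sum_{\emptyset\ne I\subseteq F}\frac{(b/q)^{|I|}}L=\frac{(1+b/q)^{|F|}-1}L .
\end{equation}
For $|F|\le jh$ this is at most $1/L$. Expand $\EE\hat g^h$ and sum over one member at a time, taking for $F$ the union of the sets carried by the remaining members. This gives $\EE\hat g^h\le(\bar g+1/L)^h$, and (i) follows from Markov's inequality.

For (ii), we may assume that $P$ contains $h$ independent $(q/h)$-random subsets. Define $\hat g'$ from one of them, with $q/h$ in place of $q$, so that $\hat g\ge h^{-j}\hat g'$. The mean of $\hat g'$ is $\bar g$. By \eqref{eq:overlap} its variance is at most $\bar g\cdot2jhb/(qL)\le\bar g^2/8$. So each of the $h$ trials gives $\hat g'\ge\bar g/2$ with probability at least $1/2$.
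\end{proof}

\begin{lemma}\label{lem:round}
Let $F$ and $G$ be multilinear polynomials whose mixed second derivatives are nonnegative on $[0,1]^W$, and let $G$ be nondecreasing there in each variable. For every $x\in[0,1]^W$ there is $x'\in[0,1]^W$ with at most one coordinate outside $\{0,1\}$ such that $F(x')\le F(x)$ and $G(x')\le G(x)$.
\end{lemma}

\begin{proof}
Take two fractional coordinates. In their plane there is a direction $(a,b)\ne0$ with $ab\le0$ that is orthogonal to the gradient of $G$. Choose its sign so that the derivative of $F$ is at most zero. Both polynomials are concave along this line, so neither increases as we move along it. Move until one of the two coordinates reaches $0$ or $1$, and repeat.
\end{proof}

\section{Critical sets: proof of Theorem \ref{thm:critical}}\label{sec:critical}

Put $K=\lceil16C/\eps\rceil$, $C_1=16CK$ and $L=n^{1-\eps/2}$. Define constants $\gamma_K>\dots>\gamma_1>0$ by
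\[
\gamma_K=\frac\eps8,\qquad J_j=\left\lceil\frac{65K^2C_1^2}{\gamma_{j+1}^2}\right\rceil,\qquad\gamma_j=\frac{\gamma_{j+1}}{16(J_j+1)} .
\]
Let $\delta=\gamma_1$ and $m_j=Ln^{-2\gamma_j}$. Suppose, for a contradiction, that the event in the theorem has probability at least $n^{-C}$.

\subsection{Traces}

Let $X$ be the blue set of a coloring conditioned on this event, and let $A=A(X)$ be a red member that witnesses it. Obtain $X^*$ by adding to $X$ a uniformly random subset of $A$, so that $X=X^*\setminus A$. Denote the law of $(A,X^*)$ by $\PP_1$.

We compare it with the law $\PP_0$ under which $A\in\cA$ has probability proportional to $2^{-|A|}$ and $X^*$ is an independent uniform subset of $V$. Here too we put $X=X^*\setminus A$. Since $\PP_1(A,X^*)\le n^C2^{-|V|-|A|}$, we have $\PP_1\le n^{2C}\PP_0$.

For $B\in\cB$ with $B\subseteq X^*$, call $B\cap A$ the \emph{trace} of $B$. The members with empty trace are the blue ones, so there are at most $n^{1-\eps}$ of them. Our first aim is to pass to a situation in which the traces of the largest size are plentiful.

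Let $Z_1\subseteq\dots\subseteq Z_K$ be independent of $(A,X^*)$, where $Z_j$ is an $n^{\gamma_j-\eps/2}$-random subset of $V$. Let $\cM_j$ be the event that $Z_j$ contains at least $m_j$ pairwise disjoint traces of size at least $j$.

\begin{claim}\label{cl:ends}
Under $\PP_1$, whp $\cM_1$ holds and $Z_K$ contains no trace of size at least $K$.
\end{claim}

\begin{proof}
The expected number of members $B\subseteq X^*$ is at most $n^{3C}$. A trace of size at least $K$ lies in $Z_K$ with probability at most $n^{-3\eps K/8}\le n^{-6C}$. This gives the second assertion.

Let $z=n^{\gamma_1-\eps/2}$. Given $X$, the set $R=A\cap X^*\cap Z_1$ is a $(z/2)$-random subset of $A$, and every critical subset of $R$ is a trace. The number of critical $\ell$-sets in $R$ has mean at least $n^{\ell-\delta}(z/2)^\ell$. Its variance divided by its squared mean is at most $n^\delta\sum_{b=1}^\ell\binom\ell b(2/(nz))^b=O(1/L)$. So whp $|R|\le nz$ and $R$ contains $\Omega(n^{-\delta}(nz)^\ell)$ critical $\ell$-sets. Each of them meets at most $\ell(nz)^{\ell-1}$ others. A greedy choice gives $\Omega(n^{1-\delta}z)=\Omega(L)$ disjoint ones, which is more than $m_1$.
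\end{proof}

Hence there is $j<K$ such that, with probability at least $1/K$, the event $\cM_j$ holds together with the following event:
\begin{equation}\label{eq:good}
\cM_{j+1}\text{ fails},\qquad\text{all traces in $Z_{j+1}$ have size}<K,\qquad|A\cap Z_{j+1}|\le2Ln^{\gamma_{j+1}}.
\end{equation}
Fix a value $Z$ of $Z_{j+1}$ for which the conditional probability is still at least $1/K$. Then \eqref{eq:good} is a property of $(A,X^*)$. Let $\PP$ be $\PP_1$ conditioned on it. From now on we work under $\PP$, and we have
\begin{equation}\label{eq:dom}
\PP\le n^{3C}\PP_0,\qquad\PP(X=x)\le n^{2C}2^{-|V|}\ \text{ for all }x,\qquad\PP(\cM_j)\ge1/K .
\end{equation}
Write $\gamma=\gamma_{j+1}$, $\eta=\gamma_j$ and $J=J_j$.

Let $S=S(A,X^*)$ be the union of a maximal family of disjoint traces of size greater than $j$ in $Z$. Then $|S|\le Km_{j+1}\le m_j/2$, and
\begin{equation}\label{eq:cap}
\text{every trace contained in $Z\setminus S$ has at most $j$ elements.}
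\end{equation}

\subsection{A random member and four predictions}

Put $a=n^{4\eta}$, $t_1=n^{\gamma/2}=a^{2J+2}$ and $t_2=n^\gamma$. Give the vertices $u\in Z$ independent labels $\tau_u$, uniform on $[0,t_2]$ and independent of $(A,X^*)$. Let
\[
P_t=\{u\in Z:\tau_u\le t\},\qquad W=A\cap P_{t_1}.
\]

We select a random member $B$ as follows. Using fresh randomness, take an $(n^\eta/t_1)$-random subset of $W$. Jointly with $(A,X^*)$, it is distributed as $A\cap Z_j$. Suppose that it contains at least $m_j$ disjoint traces of size at least $j$. Then at least $m_j/2$ of these avoid $S$, and they have size exactly $j$ by \eqref{eq:cap}. Let $T$ be one of them, chosen uniformly, and let $B$ be a member with trace $T$. Otherwise put $B=T=\emptyset$. By \eqref{eq:dom}, $\PP(T\ne\emptyset)\ge1/K$.

Let $\omega$ be the conditional law of $B$ given $(A,X^*,\tau)$, with the outcome $B=\emptyset$ omitted. It depends only on $(A,X^*,W)$. For every nonempty $I\subseteq A$,
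\begin{equation}\label{eq:spread}
\omega\{B':I\subseteq B'\}\le\frac2{m_j}\left(\frac{n^\eta}{t_1}\right)^{|I|}\le\frac1L\left(\frac a{t_1}\right)^{|I|}.
\end{equation}
In particular, each member has mass at most $1/L$. Call a vertex $u$ \emph{light} if $u\notin A$ and $\omega\{B':u\in B'\}\le1/L$. Let $B^\circ$ be the set of light vertices of $B$.

For $0\le i\le J$ put $y_i=a^{2i}$ and $\beta_i=1/(Ly_i\ln^4n)$. Fix a \emph{scale} $i\in\{1,\dots,J\}$, and let $y$ be uniform on $[y_i,2y_i]$ and independent of everything above. The set $A\cap P_y$ is the observer's sample. Its expected size is at most $4Ly_i$.

For $t\in[t_1,t_2]$ and $u\in P_t$ define
\begin{align*}
d_u&=\PP_0\big(u\in A\mid A\cap P_y,\ X\setminus P_t\big),\\
d'_u&=\PP_0\big(u\in A\mid A\cap(P_y\cup T),\ X\setminus P_t\big),\\
\tilde d_u&=\PP\big(u\in A\mid A\cap P_y,\ X\setminus P_t,\ X^*\cap P_t,\ S\big),\\
Q_u&=\PP\big(u\in B^\circ\mid\tau,\ A,\ T,\ X\setminus P_t\big).
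\end{align*}
In the first three lines, the conditional probability is computed with $P_y$, $P_t$ and $T$ treated as fixed sets, and is then evaluated at the actual outcome. All expectations are taken under $\PP$.

The quantity $Q_u$ is a function of $(A,W,P_t,X\setminus P_t,T)$. It does not depend on the scale, and it vanishes for $u\in A$. Since $d_u$ and $d'_u$ are determined by $y$ and the variables on which $Q_u$ is conditioned,
\begin{equation}\label{eq:tower}
\EE\sum_{u\in P_t}d_uQ_u=\EE\sum_{u\in B^\circ\cap P_t}d_u,\qquad
\EE\sum_{u\in P_t}d'_uQ_u=\EE\sum_{u\in B^\circ\cap P_t}d'_u .
\end{equation}
For random quantities $F_u=F_u(t)$ we write
\[
\langle F_u\rangle=\int_{t_1}^{t_2}\EE\sum_{u\in P_t}F_u(t)\,\frac{dt}t,\qquad\Lambda=\int_{t_1}^{t_2}\frac{dt}t=\frac\gamma2\ln n .
\]

\subsection{Entropy estimates}

\begin{lemma}\label{lem:energy}
At every scale $i$,
\[
\langle Q_u^2\rangle\le C_1\ln n,\qquad\big\langle(d_u-d'_u)^2\one\{u\notin A\}\big\rangle\le C_1\ln n,\qquad\langle d_u^2\rangle\le C_1Ly_i\ln n .
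\]
\end{lemma}

\begin{proof}
Let $F_u$ be one of $Q_u^2$, $(d_u-d'_u)^2\one\{u\notin A\}$ and $d_u^2\one\{u\notin P_y\}$. Fix $A$, $X^*$, $y$ and all labels except $\tau_u$. If $u\notin A$, then $\tau_u$ does not affect $\omega$. So in all three cases the conditional expectation of $F_u(t)$ is the same for all $\tau_u\in(y,t]$, and it is no larger for $\tau_u\le y$. Hence $\EE[F_u(t)\one\{u\in P_t\}]\le(t/t_2)\,\EE[F_u(t)\mid\tau_u=t]$. Integrating, we get
\begin{equation}\label{eq:time}
\langle F_u\rangle\le\EE\sum_{u\in Z:\ \tau_u>t_1}F_u(\tau_u).
\end{equation}

Now fix $\tau$ and $y$. Reveal the bits $\xi_u=\one\{u\in X\}$, first on $V\setminus Z$ and then on $Z$ in decreasing order of labels. Just before $u\in Z$ is revealed, the past is $X\setminus P_{\tau_u}$. We apply Lemma \ref{lem:chain} with several choices of $G$ and $\QQ$. Note that $T$ takes at most $n^{CK}$ values and that $3C+CK\le2CK$.

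\emph{First bound.} Take $G=(A,T)$, and let $\QQ$ be $\PP_0$ together with an independent uniform value of $T$. Then $\PP\le n^{2CK}\QQ$. For $u\notin A$ the prediction of $\QQ$ is $1/2$. So the predictions $p_u$ of $\PP$ satisfy
\[
\EE\sum_{u\notin A}(p_u-1/2)^2\le CK\ln n .
\]
Next take $G=(A,B)$, and let $\QQ(A,X^*,B)$ be proportional to $\PP_0(A,X^*)\one\{B\subseteq X^*\}$, where $B\in\cB\cup\{\emptyset\}$. The normalizing constant is at most $1+n^C$, so again $\PP\le n^{2CK}\QQ$. For $u\notin A$ the prediction of $\QQ$ is $(1+\one\{u\in B\})/2$. If the prediction of $\PP$ exceeds it by $e_u$, then $\EE\sum_{u\notin A}e_u^2\le CK\ln n$. Averaging over $B$, we obtain for $u\notin A$
\[
Q_u\le\PP(u\in B\mid A,T,\text{past})=2(p_u-1/2)-2\,\EE[e_u\mid A,T,\text{past}].
\]
By Jensen's inequality and \eqref{eq:time}, $\langle Q_u^2\rangle\le16CK\ln n$.

\emph{Second bound.} Take $G=(A\cap P_y,T)$. Let $\QQ_1$ be $\PP_0$ with an independent uniform $T$, and let $\QQ_2(A,X^*,T)$ be proportional to $\PP_0(A,X^*)\one\{T\subseteq A\}$. Both satisfy $\PP\le n^{2CK}\QQ_b$. Their predictions are $(1-d_u)/2$ and $(1-d'_u)/2$. Comparing each with the prediction of $\PP$ and using \eqref{eq:time} gives the bound $16CK\ln n$.

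\emph{Third bound.} Take $G=A\cap P_y$ and $\QQ_1=\PP_0$, with prediction $(1-d_u)/2$. Under $\QQ_2$, let $X$ be uniform and let $G$ be an independent set with probability proportional to $|V|^{-|G|}$. Its prediction is $1/2$. By \eqref{eq:dom},
\[
D(\PP\|\QQ_1)\le3C\ln n,\qquad D(\PP\|\QQ_2)\le2C\ln n+1+C\,\EE|G|\ln n .
\]
After averaging over $\tau$ and $y$ we get $\langle d_u^2\one\{u\notin P_y\}\rangle\le17CLy_i\ln n$. For $u\in P_y$ we have $d_u=\one\{u\in A\}$, so these vertices add at most $4Ly_i\Lambda$.
\end{proof}

The next lemma says that the extra information used by $\tilde d_u$ hardly helps. Put $\Delta_u=\big(\tilde d_u^{\,1/2}-d_u^{1/2}\big)^2$.

\begin{lemma}\label{lem:pin}
At every scale and for every $t\in[t_1,t_2]$, we have $\EE\sum_{u\in P_t}\Delta_u\le Ln^{-\gamma}$.
\end{lemma}

\begin{proof}
Fix $P_t$ and take $G=(X\setminus P_t,X^*\cap P_t,S)$. Let $\QQ$ be $\PP_0$ together with an independent uniform set $S$ of size at most $Km_{j+1}$. Then
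\[
D(\PP\|\QQ)\le D_0:=3C\ln n+Km_{j+1}\ln(|V|+1)=O(Ln^{-2\gamma}\ln n).
\]
Under $\QQ$, the pair $(X^*\cap P_t,S)$ is independent of $(A,X\setminus P_t)$.

Write $\Delta_u(P)$ for $\Delta_u$ with a set $P$ in place of $P_y$. Reveal the bits $\one\{u\in A\}$, $u\in P_t$, in increasing order of labels. Lemma \ref{lem:chain} gives $\EE\sum_{u\in P_t}\Delta_u(P_{\tau_u}\setminus\{u\})\le D_0$. The labels in $P_t$ are independent and uniform on $[0,t]$, and $\Delta_u(P)=0$ when $u\in P$. Therefore
\[
\frac1t\int_0^t\EE\sum_{u\in P_t}\Delta_u(P_x)\,dx\le D_0 .
\]
The average over $x\in[y_i,2y_i]$ is thus at most $tD_0/y_i\le Ln^{-\gamma}$.
\end{proof}

\subsection{The predicted intersection}

Given $A$, $X^*$, $y$, the set $P_{t_1}$ and the labels outside it, $P_y$ is a $(y/t_1)$-random subset of $P_{t_1}$ that is independent of $B$. Under this conditioning we use Lemma \ref{lem:sample} for $\omega$, with
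\[
T_{B'}=B'\cap A,\qquad b=a/t_1,\qquad q=y/t_1,\qquad h=\lfloor\ln^2n\rfloor .
\]
Its hypotheses hold by \eqref{eq:spread}, and part (ii) applies whenever $\bar g\ge\beta_{i-1}$. All sums to which we apply it are bounded by a fixed power of $n$. So the exceptional events, of probability $2^{-h}$, contribute $o(n^{-\gamma})$ to their expectations.

The set $P_y\cup T$ is distributed as $P_y$ conditioned to contain $T$. Hence, for any functions $g_u$ that are determined by the above conditioning,
\begin{equation}\label{eq:palm}
\EE\sum_{u\in P_t}d'_u\,g_u(B)=\EE\sum_{u\in P_t}d_u\,\hat g_u,\qquad\text{where }g_u(\emptyset)=0 .
\end{equation}

\begin{lemma}\label{lem:signal}
At every scale, $\langle d_uQ_u\rangle\ge\Lambda/(3K)$ and $\langle d'_uQ_u\rangle\le5\Lambda n^{-\gamma}$.
\end{lemma}

\begin{proof}
Fix $t$. Call $B'\in\cB$ \emph{admissible} if $B'\subseteq(X\setminus P_t)\cup(X^*\cap P_t)$ and $B'\cap S=\emptyset$. Equivalently, $B'\subseteq X^*$ and its trace lies in $P_t\setminus S$. All members in the support of $\omega$ are admissible, and admissibility is determined by the variables on which $\tilde d_u$ is conditioned. This has two consequences.

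First, by \eqref{eq:cap}, an admissible member that already has $j$ vertices in the sample has no other vertex in $A$. Thus
\begin{equation}\label{eq:zero}
\text{if $\omega(B')>0$ and $B'\cap A\subseteq P_y$, then $\tilde d_u=0$ for all $u\in(B'\cap P_t)\setminus A$.}
\end{equation}
Second, at most $n^{1-\eps}$ admissible members miss $A$. Taking the conditional expectation of their number gives
\begin{equation}\label{eq:hit}
\sum_{B'\text{ admissible}}\max\Big\{0,\ 1-\sum_{u\in B'\cap P_t}\tilde d_u\Big\}\le n^{1-\eps}.
\end{equation}

For the upper bound, let $g_u(B')$ be the indicator that $u$ is light and lies in $B'$. Then $\bar g_u\le1/L$, so $\hat g_u\le4/L$ outside an exceptional event. If $\hat g_u>0$, then $\tilde d_u=0$ by \eqref{eq:zero}, and so $d_u=\Delta_u$. By \eqref{eq:tower}, \eqref{eq:palm} and Lemma \ref{lem:pin},
\[
\EE\sum_{u\in P_t}d'_uQ_u\le\frac4L\,\EE\sum_{u\in P_t}\Delta_u+o(n^{-\gamma})\le5n^{-\gamma}.
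\]

For the lower bound, recall that each member has mass at most $1/L$. So \eqref{eq:hit} yields
\[
\EE\sum_{u\in B\cap P_t}\tilde d_u\ge\frac1K-n^{-\eps/2}.
\]
We split this sum into three parts.
\begin{itemize}
\item Let $u\in B\setminus A$ not be light. The members containing $u$ have mass more than $1/L\ge\beta_{i-1}$. By Lemma \ref{lem:sample}(ii), outside an exceptional event one of them has its trace in $P_y$, and then $\tilde d_u=0$ by \eqref{eq:zero}. These vertices contribute $o(1)$.
\item By \eqref{eq:spread}, the vertices of $T$ contribute at most
\[
\frac a{Lt_1}\EE\sum_{u\in A\cap P_t}\tilde d_u=\frac a{Lt_1}\EE\sum_{u\in P_t}\tilde d_u^{\,2}\le\frac a{Lt_1}\EE\sum_{u\in P_t}\big(2d_u^2+8\Delta_u\big).
\]
By Lemmas \ref{lem:energy} and \ref{lem:pin}, the integral of this against $dt/t$ is $O(ay_i\ln n/t_1)=o(1)$.
\item We have $\tilde d_u\le2d_u+2\Delta_u$, and a light vertex lies in $B$ with conditional probability at most $1/L$. So the vertices of $B^\circ$ contribute at most $2\,\EE\sum_{u\in P_t}d_uQ_u+2n^{-\gamma}$.
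\end{itemize}
Integrating over $t$, we get $2\langle d_uQ_u\rangle\ge(1/K-o(1))\Lambda$.
\end{proof}

\subsection{Comparing the scales}

For $B'$ in the support of $\omega$, let $Q_u(B')$ be the value that $Q_u$ takes when $T=B'\cap A$. For $0\le i\le J$, let $\theta_{u,i}$ be the least $\theta\ge0$ such that
\[
\omega\{B':Q_u(B')>\theta\}\le\beta_i .
\]
These thresholds satisfy $\theta_{u,0}\le\dots\le\theta_{u,J}$, and they do not depend on $y$ or $P_y$. We show that at scale $i$ almost all of $\langle d_uQ_u\rangle$ comes from the range $\theta_{u,i-1}<Q_u\le\theta_{u,i}$.

\emph{Large values.} Given $(A,X^*,\tau,y)$, the number $d_u$ is fixed, and $Q_u>\theta_{u,i}$ has probability at most $\beta_i$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:energy},
\[
\big\langle d_uQ_u\one\{Q_u>\theta_{u,i}\}\big\rangle\le\big(\beta_i\langle d_u^2\rangle\langle Q_u^2\rangle\big)^{1/2}\le\frac{C_1}{\ln n}.
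\]

\emph{Small values.} Let $\theta=\theta_{u,i-1}$. There is nothing to estimate if $\theta=0$. If $\theta>0$, then by minimality the members with $Q_u(B')\ge\theta$ have mass more than $\beta_{i-1}$. So Lemma \ref{lem:sample}(ii) applies to $g=\min\{Q_u/\theta,1\}$. Outside an exceptional event,
\[
\sum_{B'}\omega(B')Q_u(B')\one\{Q_u(B')\le\theta\}\le\theta\bar g\le2h^j\theta\hat g\le2h^j\widehat{Q_u}.
\]
Multiply by $d_u$, and use \eqref{eq:palm} with $g_u=Q_u$ and then Lemma \ref{lem:signal}. This gives
\[
\big\langle d_uQ_u\one\{Q_u\le\theta_{u,i-1}\}\big\rangle\le2h^j\langle d'_uQ_u\rangle+o(1)=o(1).
\]

\emph{The remaining range.} Put $Q_{u,i}=Q_u\one\{\theta_{u,i-1}<Q_u\le\theta_{u,i}\}$, and recall that $Q_u=0$ on $A$. The two estimates above and Lemmas \ref{lem:signal} and \ref{lem:energy} give
\[
\frac\Lambda{4K}\le\big\langle(d_u-d'_u)Q_{u,i}\big\rangle\le(C_1\ln n)^{1/2}\langle Q_{u,i}^2\rangle^{1/2}.
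\]
Hence $\langle Q_{u,i}^2\rangle\ge\gamma^2\ln n/(64K^2C_1)$ for each $i=1,\dots,J$. The ranges belonging to different scales are disjoint, so
\[
\frac{J\gamma^2\ln n}{64K^2C_1}\le\langle Q_u^2\rangle\le C_1\ln n .
\]
This contradicts the choice of $J$. Theorem \ref{thm:critical} is proved, and with it Proposition \ref{prop:few}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $k=n/r$ and assume, as we may, that $\eps<1$. Since $\big(\frac r{r-1}\big)^n\le4^k$, bounded values of $k$ are covered by taking $c_\eps$ small. So let $k$ be large, and let $H$ be $n$-uniform with at most $k^{1-\eps}\big(\frac r{r-1}\big)^n$ edges. We split $V$ into classes, each of which will receive two or three colors of its own.

Put $M=\big(\frac{2r-2}{2r-3}\big)^n\ge\big(1+\frac1{2r}\big)^n\ge(3/2)^k$. For $t\ge2$ and $W\subseteq V$ define
\[
\Phi_t(W)=\sum_{A\in E}\left[\Big(1-\frac1t\Big)^{|A\cap W|}+M\Big(1-\frac3{2t}\Big)^{|A\cap W|}\right].
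\]
Then $\Phi_r(V)\le2k^{1-\eps}$.

\begin{claim}\label{cl:split}
If $t\ge4$, then every $W\subseteq V$ has a subset $W'$ with $\Phi_2(W')\le4\Phi_t(W)$ and $\Phi_{t-2}(W\setminus W')\le\Phi_t(W)$.
\end{claim}

\begin{proof}
Put each $v\in W$ into $W'$ independently with probability $x_v$. Let $F(x)$ and $G(x)$ be the expectations of $\Phi_2(W')$ and $\Phi_{t-2}(W\setminus W')$. They are nonnegative combinations of the products
\[
\prod_{v\in A\cap W}\Big(1-\frac{bx_v}2\Big)\qquad\text{and}\qquad\prod_{v\in A\cap W}\Big(1-\frac{b(1-x_v)}{t-2}\Big),\qquad b\in\{1,3/2\},
\]
respectively, so Lemma \ref{lem:round} applies. At the point with all $x_v=2/t$ both equal $\Phi_t(W)$. Round this point by the lemma, and set the remaining fractional coordinate, if there is one, to $0$. This last change does not increase $G$, and it multiplies $F$ by at most $4$.
\end{proof}

Apply Claim \ref{cl:split} with $t=r,r-2,\dots$ for as long as $t\ge4$. We obtain a partition of $V$ into classes $V_c$ and numbers $s_c\in\{2,3\}$ with sum $r$, such that $\Phi_{s_c}(V_c)\le8k^{1-\eps}$ for every $c$.

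Fix a class. The second term of $\Phi$ gives $(3/2)^k4^{-|A\cap V_c|}\le8k$, so $|A\cap V_c|\ge k/4$ for every edge $A$. Let $N=\lceil4k\rceil$, and cut each set $A\cap V_c$ that has more than $N$ vertices down to $N$ vertices. The resulting sets $A'$ have sizes between $N/17$ and $N$, and
\[
\sum_{A\in E}\Big(1-\frac1{s_c}\Big)^{|A'|}\le8k^{1-\eps}+k4^k(2/3)^{4k}\le N^{1-\eps/2}.
\]
By Proposition \ref{prop:few}, they have a panchromatic $s_c$-coloring. Using disjoint sets of colors on different classes gives a panchromatic $r$-coloring of $H$. \qed

\section{Explicit bound: proof of Theorem \ref{thm:explicit}}\label{sec:explicit}

Let $|E|=\lambda\big(\frac r{r-1}\big)^n$ with $\lambda\le\frac1{2000r}\big(\frac n{\ln n}\big)^{(r-1)/r}$. Put $\theta=3\ln n/n$, so that $r^2\theta\le1/2$. Place the vertices at independent uniform points of $[0,1]$ and process them from left to right. Give each vertex the smallest color that is still missing from some edge containing it, or color $r$ if there is none. At all times, the colors present on an edge form an initial segment of $[r]$.

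The vertices of an edge cut $[0,1]$ into $n+1$ \emph{gaps}. The expected number of gaps longer than $1/r+\theta$, over all edges, is at most $\lambda(n+1)e^{-\theta n}<1/2$. Suppose that there is no such gap and that some edge $A_r$ ends up with fewer than $r$ colors.

Set $x_r=1$. Assume that an edge $A_i$ has fewer than $i$ colors to the left of $x_i$. If $A_i$ has no vertex there, stop. Otherwise let $v_{i-1}$ be its last vertex there, at position $x_{i-1}$. The color of $v_{i-1}$ is less than $i$, so some edge $A_{i-1}\ni v_{i-1}$ has fewer than $i-1$ colors to the left of $x_{i-1}$. This process stops at $i=1$ at the latest, and it covers $[0,1]$ by gaps. Since $(r-1)(1/r+\theta)<1$, it cannot stop earlier.

We obtain a \emph{chain}: edges $A_1,\dots,A_r$, not necessarily distinct, and vertices $v_i\in A_i\cap A_{i+1}$, such that $(x_{i-1},x_i)$ is a gap of $A_i$, where $x_0=0$. The lengths $g_i$ of these gaps sum to $1$ and are at most $1/r+\theta$. So they lie in $[\frac1{2r},\frac5{4r}]$, and the possible vectors $(x_1,\dots,x_{r-1})$ form a simplex of volume $(r\theta)^{r-1}/(r-1)!\le e^r\theta^{r-1}$.

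Fix the edges, the vertices $v_i$ and their positions, and let $Y=\sum_{i<i'}|A_i\cap A_{i'}|$. For a vertex $v$ put $I_v=\{i:v\in A_i\}$. A vertex other than the $v_i$ avoids the gaps of its edges with probability
\[
1-\sum_{i\in I_v}g_i\le\prod_{i\in I_v}(1-g_i)\cdot\exp\left(-\binom{|I_v|}2\frac1{4r^2}\right),
\]
as one sees by comparing the power series of the logarithms. The right side is always at least $1/9$, and $\prod_i(1-g_i)\le(1-1/r)^r$. So all these vertices avoid the gaps with probability at most $9^r(1-1/r)^{nr}e^{-Y/(4r^2)}$.

To count the choices of the $v_i$ we average over the orderings of the edges, using the following inequality from \cite[Lemma 2]{AB}:
\[
\sum_{\sigma\in S_r}\prod_{i=1}^{r-1}|A_{\sigma(i)}\cap A_{\sigma(i+1)}|\le\prod_{i=1}^r\Big(1+\sum_{i'\ne i}|A_i\cap A_{i'}|\Big)\le\Big(1+\frac{2Y}r\Big)^r .
\]
The last expression is at most $(8r^2)^re^{Y/(4r^2)}$. Hence the expected number of chains is at most
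\[
\frac{\lambda^r}{r!}\,(72e\,r^2)^r\,\theta^{r-1}\le(72e^2r\lambda)^r\left(\frac{3\ln n}n\right)^{r-1}<\frac13 .
\]
With positive probability there is neither a long gap nor a chain, and then the coloring is panchromatic. \qed

\end{document}
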